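\documentclass{amsart}
\usepackage{amssymb,mathrsfs,geometry,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Burn}{\mathrm{Burn}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\type}{\operatorname{type}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\OF}{\mathcal{O}_{\sF}(G)}
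\newcommand{\bS}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Einf}{\mathbb{E}_\infty}

\begin{document}

\title{Swan induction and descent at every height in chromatic algebraic $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a finite group act on a stable $\infty$-category of chromatic height at most $n$. We show that, for every $m\geq 0$, its $T(m)$-local $K$-theory satisfies descent from the subgroups of sectional $p$-rank at most $n+1-m$, and that this bound is sharp. For $p$-groups, the cases $m\geq n+1$ are the descent and vanishing theorems of Clausen--Mathew--Naumann--Noel. We also prove their conjecture on Swan induction for Morava $E$-theory, at all primes and heights. These results follow from a criterion for a thick ideal of finite $G$-spectra to contain an object whose geometric fixed points have nonzero Euler characteristic.
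\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper asks which subgroups of a finite group $G$ control the $T(m)$-local algebraic $K$-theory of a stable $\infty$-category with $G$-action. We fix a prime $p$. As in \cite{CMNN}, we put $T(0)=\bS[1/p]$ and $L_n^{p,f}=L_{T(0)\oplus\dots\oplus T(n)}$. We begin with two results of Clausen--Mathew--Naumann--Noel. The first concerns heights above that of the category.

\begin{theorem}[{\cite[Th.~C]{CMNN}}]\label{old1}
Let a finite $p$-group $G$ act on an $L_n^{p,f}$-local idempotent-complete stable $\infty$-category $\cC$. Then $L_{T(n+1)}K(\cC^{hG})\simeq (L_{T(n+1)}K(\cC))^{hG}$, and $L_{T(m)}K(\cC)=0$ for $m\geq n+2$.
\end{theorem}

The second concerns height zero. For an $\Einf$-ring $R$, let $\Rep(G,R)=K_0(\Fun(BG,\Perf(R)))$. One says that \emph{$R$-based Swan induction} holds for a family $\sF$ of subgroups if $1\in\Rep(G,R)\otimes\Q$ is a sum of classes induced from members of $\sF$. For $R=\Z$ it holds for the cyclic subgroups \cite{Swan}.

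\begin{theorem}[{\cite[Th.~E]{CMNN}}]\label{old2}
Let $E_n$ be a Morava $E$-theory of height $n$ at the prime $2$. Then $E_n$-based Swan induction holds for the abelian subgroups whose $2$-part has rank $\leq n+1$ and whose odd part is cyclic.
\end{theorem}

The analogous statement at every prime is \cite[Conj.~7.22]{CMNN}, where it is also proved for $n=1$. The proof of Theorem~\ref{old2} uses real sign representations, so it does not extend to odd primes.

We prove this conjecture, and show that the two theorems are the extreme cases of a statement which holds at every height.

\begin{definition}[The families $\sF_d$]
The \emph{sectional $p$-rank} $s(H)$ of a finite group $H$ is the largest $r$ such that $C_p^r$ is a quotient of a subgroup of $H$. For an abelian $p$-group this is the usual rank. We write $\sF_d$ for the family of subgroups $H\subseteq G$ with $s(H)\leq d$. It is empty if $d<0$.
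\end{definition}

\begin{definition}[Descent for a family]
Let $\OF$ be the category of orbits $G/H$ with $H\in\sF$. An $\Einf$-ring $R$ \emph{has $T(m)$-local $\sF$-descent} if the maps
\begin{gather}
L_{T(m)}E(\cC^{hG})\to L_{T(m)}\varprojlim_{G/H\in\OF^{op}}E(\cC^{hH})\to\varprojlim_{G/H\in\OF^{op}}L_{T(m)}E(\cC^{hH}),\label{coassembly}\\
L_{T(m)}\varinjlim_{G/H\in\OF}E(\cC_{hH})\to L_{T(m)}E(\cC_{hG})\label{assembly}
\end{gather}
are equivalences for every $R$-linear idempotent-complete stable $\infty$-category $\cC$ with an $R$-linear $G$-action and every additive invariant $E$, such as $E=K$.
\end{definition}

\begin{theorema}\label{thmA}
Let $m,n\geq0$ and let $R$ be an $L_n^{p,f}$-local $\Einf$-ring. Then $R$ has $T(m)$-local $\sF_{n+1-m}$-descent for every finite group $G$.

The bound $n+1-m$ is sharp. If $R$ is $p$-local with $L_{T(n)}R\neq0$, and $G$ is an abelian $p$-group of rank $\leq n+1-m$, then $R$ does not have $T(m)$-local descent for the family of proper subgroups.
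\end{theorema}

The case $R=L_n^{p,f}\bS$ covers all $L_n^{p,f}$-local $\infty$-categories. For a $p$-group, $\sF_0$ contains only the trivial subgroup. Thus $m=n+1$ gives the descent statement of Theorem~\ref{old1}, and $m\geq n+2$, where the family is empty, gives the vanishing statement. The range $0\leq m\leq n$ is the new content. Our proof of descent in Theorem~\ref{thmA} uses neither trace methods nor the purity theorem of \cite{LMMT}.

With purity, we obtain a version for arbitrary $\Einf$-rings. Let $\underline R$ denote the Borel-complete equivariant spectrum of $R$ with trivial action, so that $\Phi^{C_p}\underline R=R^{tC_p}$.

\begin{theorema}\label{thmB}
Let $m\geq1$ and $d\geq-1$. Let $R$ be an $\Einf$-ring with $L_{T(m-1)}\Phi^{C_p^{d+1}}\underline R=0$. Then $R$ has $T(m)$-local $\sF_d$-descent for every finite group $G$.
\end{theorema}

The case $d=-1$ is \cite[Th.~A]{CMNN}, and the case $d=0$ for $p$-groups is \cite[Th.~B]{CMNN}. At height zero we prove the following.

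\begin{theorema}\label{thmC}
Let $G$ be a finite group.
\begin{enumerate}
\item If $R$ is an $L_n^{p,f}$-local $\Einf$-ring, $n\geq 0$, then $\Rep(G,R)[1/p]$ is generated by classes induced from $\sF_{n+1}$.
\item For every prime $p$ and every $n\geq1$, $E_n$-based Swan induction holds for the abelian subgroups whose $p$-part has rank $\leq n+1$ and whose prime-to-$p$ part is cyclic. That is, \cite[Conj.~7.22]{CMNN} is true.
\end{enumerate}
\end{theorema}

We also obtain Swan induction for $ko$, $ku$ and $tmf$ (Proposition~\ref{connective}). On the other hand, the height of an $\Einf$-ring does not by itself predict its Swan induction family. For $k\geq2$, we show that $\Z/p^k$-based Swan induction fails for the trivial subgroup of $C_p$ (Proposition~\ref{counterexample}). This answers the question in \cite[Rem.~7.23]{CMNN}.

Theorems~\ref{thmA}, \ref{thmB} and \ref{thmC} come from a result about finite $G$-spectra. Write $\chi_G(Y)$ for the Euler characteristic of $H_*(\Phi^GY;\Q)$.

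\begin{theorema}\label{thmD}
Let $G$ be a finite $p$-group and $X$ a compact $p$-local $G$-spectrum. The following are equivalent.
\begin{enumerate}
\item The thick $\otimes$-ideal generated by $X$ contains an object $Y$ with $\chi_G(Y)\neq0$.
\item $H_*(\Phi^HX;\Q)\neq0$ for every normal subgroup $H\subseteq G$ with $G/H$ cyclic.
\end{enumerate}
In this case one can take $\chi_G(Y)$ to be a power of $p$.
\end{theorema}

This is a chromatic analog of Oliver's theorem on the Euler characteristics of fixed sets in finite acyclic complexes \cite{Oliver}. It yields a finite $C_p^{n+2}$-spectrum $Y$ with $K(n)_*Y=0$ and $\chi_{C_p^{n+2}}(Y)\neq0$. Counting the cells of $Y$ gives the relation that Swan induction requires.

To prove Theorem~\ref{thmD}, we measure classes in $K_0$ by the dimension of the Morava $K$-theory of their representatives. This defines a seminorm. Using a Heisenberg group, we find an operator of norm at most $p^{n(r+1)}$ which multiplies the relevant classes for $C_p^r$ by $p^{\binom r2+n}$. For large $r$ these classes must therefore have seminorm zero, and a counting argument lowers $r$ to $n+2$. Finally, an idempotent of J.~Smith turns a small object into an acyclic one.

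The last step adapts the method of Kuhn--Lloyd \cite{KL}, with Euler characteristics in place of their dimensions. The use of projective spaces with Heisenberg actions comes from the proof of Swan's theorem in \cite[Th.~7.5]{CMNN}. We also rely on the description of the Balmer spectrum of finite $G$-spectra in \cite{BS,BHN}.

Theorem~\ref{old1} has been developed in other directions, all at heights $m\geq n+1$. Ben-Moshe--Carmeli--Schlank--Yanovski extend its descent statement to $\pi$-finite $p$-groups \cite{BCSY}, and Ben-Moshe gives another proof of its vanishing statement \cite{BM}. Burklund--Clausen have announced $T(n+1)$-local descent for $T(n)$-local Galois extensions with arbitrary finite Galois group; see \cite[Rem.~3.30]{Jin}. We neither use nor reprove these extensions.

Two questions remain open here. We do not determine exactly which nonabelian members of $\sF_{n+1-m}$ are needed when $R=L_n^{p,f}\bS$. We also do not know whether the hypothesis of Theorem~\ref{thmB} can be weakened to $L_{T(m+d)}R=0$.

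\subsection*{Conventions}
We write $\Sp_G$ for genuine $G$-spectra and $\Phi^H$ for geometric fixed points. A $G$-spectrum is \emph{finite} if it lies in the smallest stable subcategory containing the orbits. For such a $Y$, counting cells gives
\begin{equation}\label{cells}
[Y]=\chi_G(Y)\,[\bS]+\sum_{H\subsetneq G}a_H[G/H_+],\qquad a_H\in\Z,
\end{equation}
in $K_0$. We put $K(0)=H\Q$. The $p$-local version of $L_n^{p,f}$ is denoted $L_n^f$, with $L_{-1}^f=0$.

Let $\Burn(G)$ be the Burnside ring. The \emph{mark} at $H$ of a finite $G$-complex $T$ is $\chi(T^H)$. Marks identify $\Burn(G)\otimes\Q$ with the ring of $\Q$-valued functions on conjugacy classes of subgroups. We write $e_G$ for the idempotent with mark $1$ at $G$ and mark $0$ at proper subgroups. Additive invariants and the categorical orbits $\cC_{hH}$ are as in \cite[Sec.~2]{CMNN}.

\section{A seminorm on the Grothendieck group}

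Let $\Gamma$ be a finite group. For $n\geq1$, let $\sM_n(\Gamma)$ be the $\infty$-category of compact objects in $\Fun(B\Gamma,\Sp_{T(n)})$. It is the thick subcategory generated by $\Gamma_+\otimes T(n)$. Put $\sM_0(\Gamma)=\Perf(\Q[\Gamma])$. For $Z\in\sM_n(\Gamma)$, let
\[ |Z|=\dim_{K(n)_*}K(n)_*Z<\infty, \]
computed on the underlying spectrum.

\begin{definition}[The seminorm]
For $y\in K_0(\sM_n(\Gamma))\otimes\Q$, set
\[ \|y\|=\inf\bigl\{\,|Z|/k \;:\; k\geq1,\ Z\in\sM_n(\Gamma),\ [Z]=ky\,\bigr\}. \]
Taking sums and suspensions shows that this is a seminorm. Let $\sV_n(\Gamma)$ be the normed $\Q$-vector space obtained by dividing out the classes of seminorm zero.
\end{definition}

Call an exact functor $F\colon\sM_n(\Gamma)\to\sM_n(\Gamma')$ \emph{bounded by $C$} if $|FZ|\leq C|Z|$ for all $Z$. It then induces a linear map $\sV_n(\Gamma)\to\sV_n(\Gamma')$ of norm at most $C$. Tensoring with a finite $\Gamma$-set is bounded, so $\sV_n(\Gamma)$ is a module over $\Burn(\Gamma)\otimes\Q$. The aim of this section is the following result.

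\begin{theorem}\label{mono}
If $\Gamma$ is nonabelian, or if $\dim_{\F_p}\Hom(\Gamma,C_p)\geq n+2$, then $e_\Gamma\sV_n(\Gamma)=0$.
\end{theorem}

For $n=0$ the group is noncyclic, so $e_\Gamma$ has zero character and the claim follows. For the rest of the section we assume $n\geq1$. Tensor products and homotopy orbits in $\Fun(B\Gamma,\Sp_{T(n)})$ are $T(n)$-localized.

\subsection{Bounded functors}
For a homomorphism $f\colon\Gamma'\to\Gamma$, let $f^*$ be restriction and $f_!$ its left adjoint.

\begin{lemma}\label{bounded}
The functors $f^*$ and $f_!$ preserve compact objects and are bounded.
\end{lemma}

\begin{proof}
Let $N=\ker f$. Write $T(n)=L_{T(n)}F$ with $F$ finite of type $n$, and give it the trivial $N$-action. It corepresents $M\mapsto\mathbb DF\otimes M^{hN}$, where $\mathbb D$ denotes the dual. By Kuhn's theorem \cite{Kuhn}, $M^{hN}\simeq M_{hN}$ in $\Sp_{T(n)}$, so this functor preserves colimits. Hence $T(n)\in\sM_n(N)$.

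The object $f^*(\Gamma_+\otimes T(n))$ is a finite sum of copies of $\Gamma'/N_+\otimes T(n)$, so $f^*$ preserves compact objects. It is bounded by $1$. The functor $f_!$ preserves compact objects because $f^*$ preserves colimits.

It remains to bound $f_!$. The underlying spectrum of $f_!Z$ is a sum of $[\Gamma:f(\Gamma')]$ copies of $Z_{hN}$. Being compact, $T(n)$ is a retract of an iterated extension of $C$ shifts of $N_+\otimes T(n)$, for some $C$. So $T(n)\otimes Z_{hN}$ is a retract of an iterated extension of $C$ shifts of $T(n)\otimes Z$. Since $0<|T(n)|<\infty$, the K\"unneth formula gives $|Z_{hN}|\leq C|Z|$.
\end{proof}

If $f$ is surjective, the projection formula gives
\begin{equation}\label{projection}
f_!f^*Z\simeq Z\otimes BN_+,
\end{equation}
where $BN$ carries the $\Gamma$-action with homotopy orbits $B\Gamma'$.

The next result lets us compute in $\sV_n$ as if the sphere were complex oriented. It holds because $MU$ has only even cells and their number grows subexponentially.

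\begin{proposition}\label{orientation}
Let $X$ be a space with $\Gamma$-action such that $-\otimes X_+$ preserves $\sM_n(\Gamma)$. Suppose there is a map $X_{h\Gamma}\to\CP^\infty$ for which $K(n)_*X\to K(n)_*\CP^\infty$ is injective with image $K(n)_*\CP^{d-1}$. Then $[Z\otimes X_+]=d[Z]$ in $\sV_n(\Gamma)$ for all $Z\in\sM_n(\Gamma)$.
\end{proposition}

\begin{proof}
Let $Q=\bigoplus_{i=0}^{d-1}S^{2i}$. The powers $1,t,\dots,t^{d-1}$ of the complex orientation define a map $\Sigma^\infty_+\CP^\infty\to MU\otimes Q$. Its $MU$-linear extension restricts to an equivalence on $MU\otimes\CP^{d-1}_+$. Composing with the given map, we obtain an equivariant map $\Sigma^\infty_+X\to MU\otimes Q$, with trivial action on the target. By the hypothesis and the K\"unneth formula, its $MU$-linear extension is a $K(n)$-equivalence. Tensoring with $Z$ gives an equivariant map
\[ u\colon Z\otimes X_+\to MU\otimes Q\otimes Z \]
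with the same property.

Let $M_j$ be the $2j$-skeleton of $MU$ in a minimal cell structure, and let $a_j$ be its number of cells. Since $Z\otimes X_+$ is compact, $u$ factors through $M_c\otimes Q\otimes Z$ for some $c$. By cellular approximation, the product $M_j\otimes M_c\to MU$ factors through $M_{j+c}$. We get maps
\[ u_j\colon M_j\otimes Z\otimes X_+\to M_{j+c}\otimes Q\otimes Z \]
in $\sM_n(\Gamma)$, each compatible up to homotopy with the $MU$-linear extension of $u$.

The map $K(n)_*M_j\to K(n)_*MU$ is injective, because all cells are even. Hence $K(n)_*u_j$ is injective, and the cofiber $D_j$ of $u_j$ satisfies
\[ |D_j|=(a_{j+c}-a_j)\,d\,|Z|,\qquad [D_j]=a_{j+c}\,d\,[Z]-a_j[Z\otimes X_+]. \]
It follows that
\[ \bigl\|\,d[Z]-[Z\otimes X_+]\,\bigr\|\leq 2d\,|Z|\,\Bigl(\frac{a_{j+c}}{a_j}-1\Bigr). \]
Now $a_j$ is the number of partitions of integers $\leq j$, so $\log a_j=O(\sqrt j)$. Therefore $\liminf_j a_{j+c}/a_j=1$, and the left side is zero.
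\end{proof}

\begin{corollary}\label{relations}
Let $y\in\sV_n(\Gamma)$.
\begin{enumerate}
\item For a nonzero complex representation $V$ of $\Gamma$, we have $[\mathbb P(V)]\,y=(\dim V)\,y$.
\item Let $\pi\colon\Gamma'\to\Gamma$ be a surjection with kernel of order $p$. If some character $\Gamma'\to S^1$ is nontrivial on the kernel, then $\pi_!\pi^*y=p^ny$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), apply Proposition~\ref{orientation} to the tautological line bundle on $\mathbb P(V)$. For (2), use \eqref{projection} and apply it to $X=BC_p$ and the map $B\Gamma'\to\CP^\infty$ given by the character. The hypothesis holds with $d=p^n$ because $K(n)^*BC_p=K(n)^*[[t]]/(t^{p^n})$.
\end{proof}

\subsection{The Heisenberg argument}

\begin{proof}[Proof of Theorem~\ref{mono}]
Let $y\in e_\Gamma\sV_n(\Gamma)$. If $\Gamma$ is nonabelian, choose an irreducible representation $V$ of dimension greater than $1$. Then $\mathbb P(V)^\Gamma=\emptyset$, so $[\mathbb P(V)]e_\Gamma=0$. Corollary~\ref{relations}(1) gives $y=0$.

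Now let $r=\dim_{\F_p}\Hom(\Gamma,C_p)$.

\emph{Step 1: the case $r\geq2n+2$.} Choose a surjection $\Gamma\to A=C_p^r$, and let $A^\vee=\Hom(A,\mu_p)$. Let $V$ be the space of complex functions on $A$. Let $\mathcal H\subseteq GL(V)$ be the Heisenberg group, generated by translations, multiplications by characters, and the scalars $\mu_p$. It is a central extension of $A\times A^\vee$ by $\mu_p$, and its commutator pairing is the standard symplectic form. Put $\widetilde\Gamma=\Gamma\times_A\mathcal H$, with projection $\pi\colon\widetilde\Gamma\to\Gamma$. The kernel of $\pi$ is $A^\vee\times\mu_p\cong C_p^{r+1}$. By \eqref{projection} and the K\"unneth formula,
\begin{equation}\label{upper}
\|\pi_!\pi^*y\|\leq p^{n(r+1)}\|y\|.
\end{equation}

We next compute $\pi_!\pi^*y$ exactly. An isotropic subspace of $A\times A^\vee$ has dimension at most $r$. So the isotropic subspaces surjecting onto $A$ are the graphs of the symmetric maps $\sigma\colon A\to A^\vee$, and there are $p^{r(r+1)/2}$ of them. Let $\Lambda_\sigma\subseteq\widetilde\Gamma$ be the preimage of the graph of $\sigma$. It is normal of index $p^r$, and its image in $\mathcal H$ is abelian. We claim that
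\begin{equation}\label{marks}
[\mathbb P(V)]\cdot\pi^*e_\Gamma=\sum_\sigma[\widetilde\Gamma/\Lambda_\sigma]\cdot\pi^*e_\Gamma\quad\text{in }\Burn(\widetilde\Gamma)\otimes\Q.
\end{equation}

It suffices to compare marks at a subgroup $J$ with $\pi(J)=\Gamma$. Suppose the image of $J$ in $A\times A^\vee$ is isotropic. Then $J$ lies in exactly one $\Lambda_\sigma$, and $V|_J$ is a sum of characters, so both marks are $p^r$. Otherwise $J$ lies in no $\Lambda_\sigma$. In that case some commutator in $J$ acts on $V$ by a nontrivial scalar, so $J$ preserves no line, and both marks are $0$. This proves \eqref{marks}.

Let $\pi_\sigma\colon\Lambda_\sigma\to\Gamma$ be the restriction of $\pi$. It is surjective with kernel $\mu_p$. A faithful character of $\mu_p$ extends to the abelian image of $\Lambda_\sigma$ in $\mathcal H$, so Corollary~\ref{relations}(2) applies to $\pi_\sigma$. Let both sides of \eqref{marks} act on $\pi^*y=\pi^*e_\Gamma\cdot\pi^*y$, and apply $\pi_!$. Using both parts of Corollary~\ref{relations}, we find
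\[ p^r\,\pi_!\pi^*y=\sum_\sigma(\pi_\sigma)_!\pi_\sigma^*y=p^{r(r+1)/2+n}\,y. \]
Thus $\pi_!\pi^*y=p^{\binom r2+n}y$. Since $r\geq2n+2$, we have $\binom r2+n>n(r+1)$. So \eqref{upper} forces $y=0$.

\emph{Step 2: the case $r\geq n+2$.} We use descending induction on $r$, for all finite groups at once. Let $\pi\colon\Gamma'=\Gamma\times C_p\to\Gamma$ be the projection. By induction, $e_{\Gamma'}\sV_n(\Gamma')=0$. The proper subgroups of $\Gamma'$ surjecting onto $\Gamma$ are the graphs $\Gamma_\phi$ of the $p^r$ homomorphisms $\phi\colon\Gamma\to C_p$. Each is normal of index $p$. Comparing marks gives
\[ \pi^*e_\Gamma=e_{\Gamma'}+\frac1p\sum_\phi[\Gamma'/\Gamma_\phi]\cdot\pi^*e_\Gamma. \]
Let this act on $\pi^*y$ and apply $\pi_!$. As each $\Gamma_\phi\to\Gamma$ is an isomorphism, we obtain $\pi_!\pi^*y=p^{r-1}y$. But $\pi_!\pi^*y=p^ny$ by Corollary~\ref{relations}(2). Since $r-1>n$, we conclude that $y=0$.
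\end{proof}

\section{Euler characteristics of fixed points; proof of Theorem~\ref{thmD}}

Until Corollary~\ref{existence}, $G$ is a finite $p$-group and $\sK$ is the $\infty$-category of compact $p$-local $G$-spectra. We write $\langle Y\rangle$ for the thick $\otimes$-ideal generated by $Y\in\sK$.

\subsection{Review of finite localizations}
We use the following known results.

\begin{enumerate}
\item[(F1)] The points of the Balmer spectrum of $\sK$ are the pairs $(H,j)$, with $H$ a subgroup up to conjugacy and $0\leq j\leq\infty$. Its quasi-compact open subsets are the sets
\[ U(Y)=\{(H,j):K(j)_*\Phi^HY=0\},\qquad Y\in\sK. \]
Moreover, $Y\in\langle X\rangle$ if and only if $U(Y)\supseteq U(X)$. See \cite{Balmer,BS}.

\item[(F2)] Let $A$ be an abelian $p$-group. A function $t$ from the subgroups of $A$ to $\{0,1,\dots,\infty\}$ has the form $B\mapsto\type\Phi^BY$, for a compact $p$-local $A$-spectrum $Y$, if and only if $t(B)\leq t(B')+\rk(B'/B)$ whenever $B\subseteq B'$. See \cite[Th.~1.3]{BHN}.

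\item[(F3)] Let $W=N_G(H)/H$. The functor $\Phi^H$ is an equivalence from the $G$-spectra whose geometric fixed points vanish away from the conjugates of $H$ to $\Fun(BW,\Sp)$; see for example \cite{Glasman}. For $j\geq1$, the functor $L_{T(j)}$ is an equivalence from the $L_j^f$-local, $L_{j-1}^f$-acyclic spectra to $\Sp_{T(j)}$; see \cite[Sec.~3]{Bousfield}.

\item[(F4)] Let $L$ be the finite localization away from a thick subcategory $\mathscr I\subseteq\sK$. Let $Z$ be a compact object of the $L$-local category, and suppose $a\in K_0(\sK)$ maps to $[Z]$. Then there is $Y\in\sK$ with $LY\simeq Z$ and $[Y]=a$.
\end{enumerate}

Here (F4) is a form of the Neeman--Thomason theorem. The compact local objects are the idempotent completion of $\sK/\mathscr I$ \cite{Neeman}. A dense stable subcategory injects on $K_0$ and contains every object whose class lies in the image \cite{Thomason}. So $Z$ lifts to $\sK$, and the class of the lift can be corrected by adding an object of $\mathscr I$.

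\begin{lemma}\label{finite}
Every object of $\sK$ is the $p$-localization of a finite $G$-spectrum.
\end{lemma}

\begin{proof}
The localizations of finite $G$-spectra form a dense stable subcategory. By \cite{Thomason}, it suffices to show that the orbits generate $K_0(\sK)$. Filter $\sK$ by the thick subcategories generated by the orbits in a family, adding one conjugacy class $(H)$ at a time. Up to idempotent completion, the subquotients are $\Perf(\bS_{(p)}[W])$ with $W=N_G(H)/H$. The ring $\Z_{(p)}[W]$ is local, so $K_0$ of this subquotient is generated by the image of $G/H_+$. The exact sequences in $K_0$ finish the proof.
\end{proof}

\subsection{From small objects to acyclic objects}
The next lemma is the Euler characteristic version of the argument of \cite{KL}, which is based on J.~Smith's construction \cite[App.~C]{Ravenel}.

\begin{lemma}\label{smith}
Let $Y\in\sK$, $H\subseteq G$ and $0\leq j<\infty$. Suppose that $|\chi_G(Y)|>\dim K(j)_*\Phi^HY$. Then there is $Y'\in\langle Y\rangle$ with $K(j)_*\Phi^HY'=0$ and $\chi_G(Y')\neq0$.
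\end{lemma}

\begin{proof}
Let $V=K(j)_*\Phi^HY$ have $a$ even and $b$ odd generators, and put $k=a+b+1$. After suspending $Y$ if necessary, we may assume that $c=\chi_G(Y)\geq k$.

Let $\lambda$ be the partition with rows $\lambda_i=(p-1)(k+1-i)$ for $1\leq i\leq k$, and let $q=\sum_i\lambda_i$. Consider the box in row $i$ and column $(p-1)v+w$, where $1\leq w\leq p-1$. Its hook length is $p(k+1-i-v)-w$, which is prime to $p$. So the Young symmetrizer of $\lambda$, divided by the product of the hook lengths, is an idempotent $\epsilon\in\Z_{(p)}[\Sigma_q]$. Let $Y'=\epsilon Y^{\otimes q}$ be the corresponding retract of $Y^{\otimes q}$.

A permutation with $l$ cycles has supertrace $c^l$ on $H_*(\Phi^GY;\Q)^{\otimes q}$. This is also its trace on $(\Q^c)^{\otimes q}$. Hence $\chi_G(Y')=\dim\epsilon(\Q^c)^{\otimes q}$, which is positive because $\lambda$ has $k\leq c$ rows.

Next, $\lambda_{a+1}=(p-1)(b+1)>b$. By the hook theorem \cite{BR}, this implies that $\epsilon$ kills the $q$th tensor power of a rational super vector space of dimension $(a|b)$. It therefore kills that of a free $\Z_{(p)}$-supermodule of rank $(a|b)$. By base change, $\epsilon V^{\otimes q}=0$ for the signed permutation action. If $p$ is odd or $j=0$, the K\"unneth isomorphism is $\Sigma_q$-equivariant, so $K(j)_*\Phi^HY'=0$.

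If $p=2$ and $j\geq1$, an adjacent transposition acts instead by $x\otimes y\mapsto y\otimes x+v_j\,Qy\otimes Qx$, where $Q$ is a Bockstein operation with $Q^2=0$ \cite{Wurgler}. The filtration $\ker Q\subseteq V$ induces a finite $\Sigma_q$-stable filtration of $V^{\otimes q}$. The action on its associated graded is the permutation action. So $\epsilon$ acts nilpotently, and hence as zero.
\end{proof}

\subsection{The construction}

\begin{proof}[Proof of Theorem~\ref{thmD}]
Suppose $H$ is normal with $G/H$ cyclic. For $Y\in\sK$, the number $\chi_G(Y)$ is the Lefschetz number of a generator of $G/H$ on $H_*(\Phi^HY;\Q)$. Indeed, both are additive and they agree on orbits, so Lemma~\ref{finite} applies. If $\Phi^HX$ is rationally trivial, then so is $\Phi^HY$ for all $Y\in\langle X\rangle$. Thus (1) implies (2).

Assume (2). Then $\Phi^GX$ has type $0$. Every subgroup is joined to $G$ by a subnormal chain with quotients $C_p$, so all $\Phi^HX$ have finite type by (F2). Hence $U(X)$ is a finite $T_0$-space, and there is a chain of open subsets
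\[ \emptyset=U_0\subset U_1\subset\dots\subset U_l=U(X) \]
which adds one point at a time. By (F1), choose $X_i\in\sK$ with $U(X_i)=U_i$. We show by induction that $\langle X_i\rangle$ contains an object with $\chi_G\neq0$. For $i=0$, take the sphere.

Let $U_i=U_{i-1}\cup\{(H,j)\}$, and let $Y\in\langle X_{i-1}\rangle$ satisfy $\chi_G(Y)\neq0$. The spectra $\Phi^HX_i$ and $\Phi^HX_{i-1}$ have types $j+1$ and $j$. At subgroups not conjugate to $H$, the two types agree.

Let $L$ and $L'$ be the finite localizations of $p$-local $G$-spectra away from $\langle X_i\rangle$ and $\langle X_{i-1}\rangle$. Let $\mathscr E$ consist of the $L$-local, $L'$-acyclic objects. It is generated under colimits by $L\langle X_{i-1}\rangle$. So an object of $\mathscr E$ is compact in $\mathscr E$ if and only if it is compact in the $L$-local category. In particular, $LY$ is a compact object of $\mathscr E$.

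Each $\Phi^J$ is symmetric monoidal and preserves colimits and compact objects. Hence $\Phi^JL\simeq L^f_{t-1}\Phi^J$ with $t=\type\Phi^JX_i$, and similarly for $L'$. Thus $M$ lies in $\mathscr E$ exactly when $\Phi^JM=0$ for $J$ not conjugate to $H$, and $\Phi^HM$ is $L_j^f$-local and $L_{j-1}^f$-acyclic. By (F3), the compact objects of $\mathscr E$ are identified with $\sM_j(W)$, where $W=N_G(H)/H$. Under this identification, $|M|=\dim K(j)_*\Phi^HM$, and a finite $G$-set $T$ acts through the $W$-set $T^H$.

We claim that
\begin{equation}\label{small}
\bigl\|\,e_G[LY]\,\bigr\|=0.
\end{equation}
Comparing marks shows that $e_G$ acts as $0$ if $H$ is not normal, and as $e_W$ if it is. By Theorem~\ref{mono}, it remains to exclude the case where $H$ is normal and $G/H$ is abelian of rank $\leq j+1$. In that case there is a normal subgroup $H'\supseteq H$ with $G/H'$ cyclic and $\rk(H'/H)\leq j$. By (2), $\Phi^{H'}X$ has type $0$. Applying (F2) to the $H'/H$-spectrum $\Phi^HX$ gives $\type\Phi^HX\leq j$. This contradicts $(H,j)\in U(X)$, and \eqref{small} follows.

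By \eqref{small}, there are $k\geq1$ and a compact $Z\in\mathscr E$ with $[Z]=ke_G[LY]$ and $|Z|<k$. Replacing $Z$ and $k$ by a common multiple, we may assume that $ke_G\in\Burn(G)$ and that the equation holds in $K_0$ itself. By (F4), there is $Y_1\in\sK$ with $LY_1\simeq Z$ and $[Y_1]=(ke_G)[Y]$. Since $L'Y_1=0$, we have $Y_1\in\langle X_{i-1}\rangle$. Moreover,
\[ \dim K(j)_*\Phi^HY_1=|Z|<k\leq|k\chi_G(Y)|=|\chi_G(Y_1)|. \]
Lemma~\ref{smith} gives $Y_2$ with $\chi_G(Y_2)\neq0$ and $U(Y_2)\supseteq U_{i-1}\cup\{(H,j)\}$. So $Y_2\in\langle X_i\rangle$. This completes the induction and proves (1).

Finally, the values of $\chi_G$ on $\langle X\rangle$ form a subgroup $c\Z$ with $c>0$. Choose $Y\in\langle X\rangle$ with $\chi_G(Y)=c$, and let $\ell\neq p$ be a prime. The $C_\ell$-invariant summand of $Y^{\otimes\ell}$ has $\chi_G=(c^\ell+(\ell-1)c)/\ell$. This must be a multiple of $c$, so $c^{\ell-1}\equiv1\pmod\ell$. Hence $\ell\nmid c$, and $c$ is a power of $p$.
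\end{proof}

We will use the norm $N_J^G$ of \cite{HHR}. It is symmetric monoidal, preserves finite objects, and satisfies $\Phi^GN_J^G\simeq\Phi^J$. Its restriction to a subgroup is given by the double coset formula.

\begin{corollary}\label{existence}
Let $n\geq0$ and let $G$ be any finite group with $s(G)\geq n+2$. There is a finite $G$-spectrum $Y$ whose underlying spectrum is $L_n^{p,f}$-acyclic and for which $\chi_G(Y)$ is a power of $p$.
\end{corollary}

\begin{proof}
First let $G=A=C_p^{n+2}$. By (F2), there is a compact $p$-local $X$ with $\type\Phi^BX=\max(n+1-\rk B,0)$ for all $B\subseteq A$. It satisfies condition (2) of Theorem~\ref{thmD}. Together with Lemma~\ref{finite}, this gives a finite $A$-spectrum $Y_1$ whose underlying spectrum has type $\geq n+1$ at $p$, with $\chi_A(Y_1)$ a power of $p$.

We must also make the underlying spectrum vanish after inverting $p$. For $B=C_p^2$, there is an isomorphism of $B$-modules
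\[ \Z[1/p][B]\oplus\Z[1/p]^{\oplus p}\cong\bigoplus_{|C|=p}\Z[1/p][B/C]. \]
Multiply it by a power of $p$ to make it integral. Every map of integral permutation modules is induced by a stable equivariant map. So we obtain a map $B_+\oplus\bS^{\oplus p}\to\bigoplus_CB/C_+$. Its fiber $Y_0$ has $\chi_B(Y_0)=p$, and its underlying spectrum is $T(0)$-acyclic. Inflate $Y_0$ along a surjection $A\to B$ and take $Y_A=Y_0\otimes Y_1$.

In general, choose $J\subseteq G$ surjecting onto $A$. Inflate $Y_A$ to $J$ and put $Y=N_J^GY_A$. Its underlying spectrum is $Y_A^{\otimes[G:J]}$, and $\Phi^GY\simeq\Phi^AY_A$.
\end{proof}

\section{Swan induction; proof of Theorem~\ref{thmC}}

By Frobenius reciprocity, the classes induced from proper subgroups form an ideal in $\Rep(H,R)$. By induction on the order, an induction theorem for a family $\sF$ therefore reduces to showing that this ideal contains $1$ for each $H\notin\sF$, after the relevant localization.

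\begin{proof}[Proof of Theorem~\ref{thmC}]
For (1), let $s(H)\geq n+2$, and take the $H$-spectrum $Y$ of Corollary~\ref{existence}. Then $R\otimes Y=0$ in $\Fun(BH,\Perf(R))$. By \eqref{cells},
\begin{equation}\label{swanrelation}
\chi_H(Y)=-\sum_{J\subsetneq H}a_J\,\mathrm{Ind}_J^H(1)\quad\text{in }\Rep(H,R).
\end{equation}
The left side is a power of $p$, as required.

For (2), there is an $\mathbb E_1$-map $MU\to E_n$ \cite{CM}. For any $\Einf$-ring receiving such a map, Swan induction holds for the abelian subgroups \cite[Th.~7.4]{CMNN}. This handles nonabelian $H$. An abelian $H$ outside the stated family has a quotient $C_p^{n+2}$, or a quotient $C_\ell^2$ with $\ell\neq p$. In the first case, apply \eqref{swanrelation}. In the second, apply \eqref{swanrelation} at the prime $\ell$ and height $0$, which is possible because $\ell$ is invertible in $E_n$.
\end{proof}

The same finite spectra give induction theorems for connective rings.

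\begin{proposition}\label{connective}
Let $R$ be a connective $\Einf$-ring with $\pi_0R=\Z$, over which $H\F_p$ is perfect. Let $n\geq0$, and suppose that $\pi_*(R\otimes F)$ is finite for some finite $p$-power torsion spectrum $F$ of type $n+1$. Then $R$-based Swan induction holds for $\sF_{n+1}$ in every finite group.
\end{proposition}

At every prime, this applies to $ko$ and $ku$ with $n=1$, and to $tmf$ with $n=2$; for $tmf$, see \cite{Mathew}.

\begin{proof}
Let $H$ and $Y$ be as in the proof of Theorem~\ref{thmC}(1). By the thick subcategory theorem, $\pi_*(R\otimes Y)$ is a finite $p$-group. The Postnikov filtration then writes $[R\otimes Y]$ as a signed sum of classes of finite $\F_p[H]$-modules. So $[R\otimes Y]$ lies in the image of restriction of scalars $\Rep(H,\F_p)\to\Rep(H,R)$, which commutes with induction. By Swan's theorem \cite{Swan}, $\Rep(H,\F_p)\otimes\Q$ is induced from cyclic subgroups, and these are proper. Now apply \eqref{cells}.
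\end{proof}

One might hope that $L_{T(n+1)}R=0$ alone implies Swan induction for $\sF_{n+1}$ whenever $n\geq-1$. The next result disproves this at $n=-1$.

\begin{proposition}\label{counterexample}
For $k\geq2$, $\Z/p^k$-based Swan induction fails for the trivial subgroup of $C_p$.
\end{proposition}

\begin{proof}
By base change, it suffices to treat $R=\Z/p^2$. Let $N=R[[u]]$, with a generator $g\in C_p$ acting by $1+pu$. We claim that the $2$-periodic Tate cohomology $\widehat H^*(C_p;M\otimes_RN)$ is finite in each degree, for every $M\in\Fun(BC_p,\Perf(R))$.

Grant this for the moment. Then
\[ h(M)=\operatorname{length}\widehat H^1(C_p;M\otimes_RN)-\operatorname{length}\widehat H^0(C_p;M\otimes_RN) \]
defines a homomorphism $\Rep(C_p,R)\to\Z$ which kills induced classes. On $N$, the element $g-1$ acts by $pu$, and the norm acts by $p$ times a unit. So $\widehat H^0(C_p;N)=pN/pN=0$ and $\widehat H^1(C_p;N)=pN/puN=\F_p$. Thus $h(R)=1$, which proves the proposition.

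To prove the claim, truncate a free $R[C_p]$-resolution of $M$. Modulo perfect $R[C_p]$-modules and shifts, this replaces $M$ by a finitely generated discrete module which is perfect over $R$. Such a module is free over $R$, say of rank $d$. The Tate groups are then finitely generated over $R[[u]]$, so it suffices to show that they vanish after inverting $u$.

Let $\mathcal O$ be the localization of $\Z_p[[u]]$ at the prime ideal $(p)$, so that $\mathcal O/p^2=N[1/u]$. Lift the action of $g$ on $M$ to $\gamma\in GL_d(\Z_p)$. Write $\gamma^p=1+p^2S$ and $(1+pu)^p=1+p^2w$. Modulo $p$, the element $w$ is $u$ for odd $p$ and $u+u^2$ for $p=2$, so it is transcendental over $\F_p$. Therefore $S+w$ is invertible over $\mathcal O$. For $\delta=(1+pu)\gamma$, it follows that $\delta^p-1$ is $p^2$ times an invertible matrix.

Now consider the exact sequence
\[ 0\to\mathcal O[T]^d\xrightarrow{T-\delta}\mathcal O[T]^d\to\mathcal O^d\to0. \]
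The element $T^p-1$ acts injectively on the last term, with cokernel $M\otimes_RN[1/u]$. Reducing modulo $T^p-1$ thus gives a two-term resolution of $M\otimes_RN[1/u]$ by free $\mathcal O[C_p]$-modules. So its Tate cohomology vanishes.
\end{proof}

\section{Descent at every height; proofs of Theorems~\ref{thmA} and \ref{thmB}}

We use equivariant $K$-theory as set up in \cite[Sec.~2]{CMNN}. For an $\Einf$-ring $R$, there is an $\Einf$-algebra $K_G(R)\in\Sp_G$ with $K_G(R)^H=K(\Fun(BH,\Perf(R)))$. Its restriction to $H$ is $K_H(R)$, and its transfers are given by induction. For $\cC$ and $E$ as in the introduction, there are $K_G(R)$-modules $E(\cC^{\mathrm{Bor}})$ and $E(\cC_{\mathrm{coBor}})$ with $H$-fixed points $E(\cC^{hH})$ and $E(\cC_{hH})$.

\subsection{Two reductions}
The first reduction is the one used in the proof of \cite[Th.~6.5]{CMNN}.

\begin{lemma}\label{reduction}
If $L_{T(m)}\Phi^HK_H(R)=0$ for all subgroups $H\notin\sF$, then $R$ has $T(m)$-local $\sF$-descent.
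\end{lemma}

\begin{proof}
For a $K_G(R)$-module $M$, consider the maps of modules
\[ E\sF_+\otimes M\to M\to F(E\sF_+,M)\to F(E\sF_+,L_{T(m)}M). \]
Let $C$ be the cofiber of any one of them. For $H\in\sF$, the restriction of $T(m)\otimes C$ to $H$ is zero. For $H\notin\sF$, the spectrum $\Phi^HC$ is a module over a $T(m)$-acyclic ring. So all geometric fixed points of $T(m)\otimes C$ vanish, and $C^G$ is $T(m)$-acyclic. Taking $M=E(\cC^{\mathrm{Bor}})$ gives \eqref{coassembly}, and taking $M=E(\cC_{\mathrm{coBor}})$ gives \eqref{assembly}.
\end{proof}

The second reduction trades height $m$ for $m$ extra factors of $C_p$.

\begin{proposition}\label{criterion}
Let $m\geq1$ and $P=C_p^m$. Let $Y$ be a finite $G\times P$-spectrum with $\chi_{G\times P}(Y)\neq0$. Let
\[ S=(R\otimes Y\otimes\mathbb DY)^{hG} \]
be the endomorphism ring of $R\otimes Y$ in $\mathcal D=\Fun(BG,\Perf(R))$. If $L_{T(m)}K(S)=0$, then $L_{T(m)}\Phi^GK_G(R)=0$.
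\end{proposition}

\begin{proof}
Put $\Theta=L_{T(m)}\Phi^GK_G(R)$. The restriction of $K_{G\times P}(R)$ to $G$ is $K_G(R)$. Its residual $P$-action is induced by the action of $P$ on $\Perf(R)$, so it is trivial. We therefore have maps of $\Einf$-algebras in $P$-spectra
\[ K_{G\times P}(R)^G\to\Phi^GK_{G\times P}(R)\to\underline\Theta, \]
and hence a ring homomorphism $\theta\colon\Rep(G\times P,R)\to\Theta^0(BP)$. It kills classes induced from subgroups not containing $G$. It sends classes induced from $G\times P'$ to transfers from $BP'$. By \eqref{cells}, $\theta[R\otimes Y]$ is congruent to $\chi_{G\times P}(Y)$ modulo transfers from proper subgroups of $P$.

On the other hand, $\underline\Theta$ is Borel-complete, so $\theta$ factors as
\[ K_0(\Fun(BP,\mathcal D))\to K(\mathcal D)^0(BP)\to\Theta^0(BP). \]
The first arrow is the coassembly map, which is natural in $\mathcal D$. The functor $R\otimes Y\colon BP\to\mathcal D$ lands in the thick subcategory generated by $R\otimes Y$, which is $\Perf(S)$. The composite $K(S)\to K(\mathcal D)\to\Theta$ is null, since its source is $T(m)$-acyclic and its target is $T(m)$-local. Thus $\theta[R\otimes Y]=0$.

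It follows that the transfers from proper subgroups generate $\Theta^0(BC_p^m)\otimes\Q$. By \cite[Prop.~6.6]{CMNN}, an $\Einf$-ring with this property is $T(m)$-acyclic. So $\Theta=0$.
\end{proof}

\subsection{Local rings}
We will use Hahn's theorem \cite{Hahn}: a $T(i)$-acyclic $\Einf$-ring is $T(j)$-acyclic for all $j\geq i$.

\begin{proof}[Proof of Theorem~\ref{thmA}]
By Lemma~\ref{reduction}, we must show that $L_{T(m)}\Phi^HK_H(R)=0$ whenever $s(H)+m\geq n+2$. For $m=0$, the relation \eqref{swanrelation} shows that a power of $p$ vanishes in $\pi_0\Phi^HK_H(R)$. For $m\geq1$, we have $s(H\times C_p^m)\geq n+2$. Take the $H\times C_p^m$-spectrum $Y$ of Corollary~\ref{existence}. Then $R\otimes Y=0$, so Proposition~\ref{criterion} applies with $S=0$.

We turn to sharpness. Let $R$ be $p$-local with $L_{T(n)}R\neq0$, and let $G$ be an abelian $p$-group of rank $r\leq n+1-m$. By the redshift theorem and the chromatic Nullstellensatz \cite{BSY}, the ring $L_{T(n+1)}K(R)$ is nonzero and has an $\Einf$-map to a Morava $E$-theory $E_{n+1}$. This gives ring maps
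\[ \Phi^GK_G(R)\to\Phi^G\underline{K(R)}\to\Phi^G\underline{E_{n+1}}. \]
The last ring has nonzero $K(n+1-r)$-homology \cite[Sec.~3]{BHN}. By Hahn's theorem it is not $T(m)$-acyclic. Hence $L_{T(m)}\Phi^GK_G(R)\neq0$.

Suppose that \eqref{coassembly} consisted of equivalences for $\cC=\Perf(R)$, $E=K$ and the family of proper subgroups. Then $L_{T(m)}K_G(R)$ would be complete for this family. By \cite[Prop.~3.8]{CMNN}, its geometric $G$-fixed points would be $T(m)$-acyclic, a contradiction.
\end{proof}

\begin{example}[Morava $E$-theory]
For a finite $p$-group $G$ and $m\geq1$, we obtain a complete answer:
\[ L_{T(m)}\Phi^GK_G(E_n)\neq0\iff G\text{ is abelian of rank}\leq n+1-m. \]
The abelian case was just proved. For nonabelian $G$, the $\Einf$-ring $\Phi^GK_G(E_n)$ is rationally trivial by Theorem~\ref{thmC}(2). It is then $T(m)$-acyclic, by Hahn's theorem applied to its $p$-localization.
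\end{example}

\subsection{General rings}
We need two further results. If $\Theta$ is an $\Einf$-ring with $L_{T(i)}\Theta^{tC_p}=0$, then $L_{T(j)}\Theta=0$ for all $j\geq i+1$; see \cite[Th.~4.6]{CMNN}. If $S$ is an $\mathbb E_1$-ring with $L_m^{p,f}S=0$, where $m\geq1$, then $L_{T(m)}K(S)=0$; this is part of the purity theorem \cite{LMMT}, in the form recalled in \cite[Th.~4.8]{CMNN}.

\begin{proof}[Proof of Theorem~\ref{thmB}]
Put $A=C_p^{d+1}$ and $P=C_p^m$. By Lemma~\ref{reduction}, it suffices to show that $L_{T(m)}\Phi^GK_G(R)=0$ whenever $G$ has a subgroup $J$ with a surjection $J\to A$.

Let $B\subseteq A$ and $j=\rk(A/B)$. We first show that $\Phi^B\underline R$ is $T(i)$-acyclic for all $i\geq m+j-1$. For $j=0$, this is the hypothesis together with Hahn's theorem. For $j\geq1$, use the ring map $\Phi^{B\times C_p}\underline R\to(\Phi^B\underline R)^{tC_p}$. By induction its source is $T(m+j-2)$-acyclic, so the first result recalled above applies.

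The group $A/B\times P$ has rank $m+j$. If $m+j\geq2$, Corollary~\ref{existence} gives a finite $A/B\times P$-spectrum $Y_B$ with $\chi_{A/B\times P}(Y_B)\neq0$, whose underlying spectrum is $T(i)$-acyclic for $0\leq i\leq m+j-2$. If $m+j=1$, put $Y_B=\bS$. Inflate each $Y_B$ to $A\times P$, and let $X$ be the tensor product over all $B\subseteq A$. Then $\chi_{A\times P}(X)\neq0$. Moreover, the underlying spectrum of $Y_B$ is a tensor factor of $\Phi^BX$. Hence
\begin{equation}\label{acyclic}
T(i)\otimes\Phi^B\underline R\otimes\Phi^BX=0\qquad\text{for all }B\subseteq A\text{ and }i\geq0.
\end{equation}

Inflate $X$ to $J\times P$ and put $Y=N_{J\times P}^{G\times P}X$, so that $\chi_{G\times P}(Y)\neq0$. Let $H\subseteq G$, and let $B$ be the image of $H\cap J$ in $A$. By the double coset formula, $\Phi^BX$ is a tensor factor of $\Phi^HY$. There are also ring maps
\[ \Phi^B\underline R\to\Phi^{H\cap J}\underline R\simeq\Phi^HN_{H\cap J}^H\underline R\to\Phi^H\underline R. \]
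The first is given by inflation. The second comes from the multiplication $R^{\otimes H/(H\cap J)}\to R$, since $\underline R$ is Borel-complete.

By \eqref{acyclic}, it follows that $\Phi^H\underline R\otimes\Phi^HY$ is $T(i)$-acyclic for all $H\subseteq G$ and $i\geq0$. So the $G$-spectrum $\underline R\otimes Y\otimes\mathbb DY$ is $T(i)$-acyclic for all $i$. It is Borel-complete because $Y$ is finite, so its $G$-fixed points are $S=(R\otimes Y\otimes\mathbb DY)^{hG}$. Thus $L_m^{p,f}S=0$. Purity gives $L_{T(m)}K(S)=0$, and Proposition~\ref{criterion} completes the proof.
\end{proof}

\end{document}
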